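\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\rr{\mathbb R}
\def\cc{\mathbb C}
\def\la{\lambda}
\def\mca{\mathcal A}
\def\mcd{\mathcal D}
\def\mck{\mathcal K}
\def\mcl{\mathcal L}
\def\mcn{\mathcal N}
\def\fa{\mathfrak a}
\def\tr{\operatorname{tr}}
\def\rk{\operatorname{rank}}
\def\Ad{\operatorname{Ad}}

\title{On polynomially integrable billiards in spaces of constant curvature of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bialy, Mironov and Glutsyuk proved Bolotin's polynomial version of the Birkhoff Conjecture on surfaces of constant curvature. We extend their classification to Euclidean, spherical and hyperbolic spaces of every dimension $n\geq2$. In particular, {\it a bounded billiard in $\rr^n$ with connected $C^1$ boundary and $n$ independent commuting integrals polynomial in the velocity is an ellipsoid.} For piecewise $C^1$ boundaries, convex or not, we prove that {\it the polynomial integrals form a complete family, possibly non-commutative, if and only if the boundary consists of pieces of quadrics and hyperplanes satisfying explicit confocality conditions.} We also determine all polynomial integrals of the billiard in any quadric. The two-dimensional theorem is used once, for cones and cylinders over plane curves.
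\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

According to the Birkhoff Conjecture, ellipses are the only integrable convex planar billiards. Bolotin \cite{bol1,bol2} proposed a version in which the additional integral is polynomial in the velocity, while the boundary may be non-convex and have corners. It was proved on the plane, the sphere and the hyperbolic plane by Bialy and Mironov \cite{bm1,bm2} and Glutsyuk \cite[Theorem 1.21]{gl}: a countably piecewise $C^2$ boundary that has a curved arc and admits such an integral is made of confocal conics and certain geodesics. Here we solve the corresponding problem in all dimensions.

Let $n\geq2$, $V=\rr^{n+1}$, $E=V^*$ and $K\in\{0,\pm1\}$. The space $\Sigma$ of curvature $K$ is the connected component of
$$\{x_0^2+K(x_1^2+\dots+x_n^2)=1\}\subset V$$
through $(1,0,\dots,0)$. The space $E_x=\{\xi\in E:\xi(x)=0\}$ is identified with $T_x^*\Sigma$, and the metric on it is the restriction of the form
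$$q(\xi)=K\xi_0^2+\xi_1^2+\dots+\xi_n^2.$$
{\it Hyperplanes} of $\Sigma$ are its non-empty sections by linear hyperplanes of $V$.

A {\it billiard} is a connected domain $\Omega\subset\Sigma$ with {\it countably piecewise $C^1$ boundary}. This means that $\partial\Omega$ is a $C^1$ hypersurface near each point of a dense open subset, its {\it regular part}. A {\it polynomial integral} is a smooth function on $T\Omega$, polynomial in the velocity $v$, that is preserved by the geodesic flow and by reflections at regular boundary points. The energy $|v|^2$ is one of them. Polynomial integrals extend analytically to $T\Sigma$, see Subsection \ref{smom}.

\begin{definition}
A family of polynomial integrals is {\it complete} if, at a generic point of $T\Sigma\simeq T^*\Sigma$, the common kernel of their differentials is isotropic for the symplectic form. A billiard is {\it polynomially integrable} if its polynomial integrals form a complete family.
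\end{definition}

This is integrability in the non-commutative sense \cite{mf}. It holds if there are $n$ independent commuting polynomial integrals. It also holds if there are $2n-2$ independent ones, commuting or not. For $n=2$ it means that some polynomial integral is non-constant on $\{|v|=1\}$, which is the definition used in \cite{gl}.

\begin{theorem}\label{tsmooth}
If the boundary of a polynomially integrable billiard in $\Sigma$ is a connected $C^1$ hypersurface, then it is a hyperplane or a connected component of a quadric.
\end{theorem}

\begin{corollary}
A bounded polynomially integrable billiard in $\rr^n$ with connected $C^1$ boundary is an ellipsoid.
\end{corollary}

To treat boundaries with corners we need some terminology. We regard bilinear forms also as linear maps; thus $q:E\to V$.

\begin{definition}
A {\it curved quadric} is a set $Q=\Sigma\cap\{b(x,x)=0\}$, where $b:V\to E$ is symmetric of rank at least 3, that contains a {\it regular} point, i.e., a point with $bx\neq0$. Its {\it support} is $U=b(V)$. Its {\it dual form} is the non-degenerate form $\beta=b^{-1}$ on $U$ given by $\beta(bx,by)=b(x,y)$. Its {\it pencil} is the linear span of $\beta$ and $q|_U$.

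Two curved quadrics are {\it confocal} if they have the same support and the same pencil. A curved quadric $Q'$ is {\it subordinate} to $Q$ if every hyperplane tangent to $Q'$ is a hyperplane of symmetry of $Q$.
\end{definition}

\begin{example}
In $\rr^n$ the quadrics $\sum x_i^2/(a_i-\la)=1$ are confocal. A quadratic cone is subordinate to each sphere centered at its vertex. In $\rr^2\times\rr^2$ the cylinders over conics in the two factors are subordinate to each other.
\end{example}

\begin{definition}\label{dconf}
A {\it face} of a billiard is a curved quadric or a hyperplane having an open piece in common with the regular part of the boundary. The billiard is {\it countably confocal} if these pieces are dense in the boundary and the following conditions hold:

(i) any two curved faces are confocal, or one is subordinate to the other;

(ii) the reflection in any flat face sends each curved face to a quadric confocal with it;

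(iii) the group $\Gamma$ generated by the reflections in the flat faces has an abelian subgroup of finite index.
\end{definition}

Our main result is the following classification.

\begin{theorem}\label{tmain}
A billiard in $\Sigma$ with countably piecewise $C^1$ boundary is polynomially integrable if and only if it is countably confocal. If such a billiard has no flat faces, then it has $n$ independent commuting integrals quadratic in $v$.
\end{theorem}

For $n=2$ subordination does not occur, and (ii) describes the admissible geodesics of \cite[Proposition 2.16]{gl}. So we recover the two-dimensional classification, with $C^1$ in place of $C^2$.

The appearance of quadrics is a local phenomenon, and one suitable integral suffices for it. An {\it integral of a hypersurface} $S\subset\Sigma$ is a polynomial integral of the geodesic flow of $\Sigma$ that is preserved by reflection at each point of $S$.

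\begin{theorem}\label{tloc}
Let $S\subset\Sigma$ be a $C^1$ hypersurface. Suppose that either

(a) the integrals of $S$ form a complete family, or

(b) some non-zero integral of $S$ vanishes on $TS$.

\noindent Then a dense open subset of $S$ is a union of open pieces of curved quadrics and hyperplanes.
\end{theorem}

\begin{remark}
The number $n$ of commuting integrals cannot be lowered. Every hypersurface of revolution has $n-1$ of them: the energy and the quadratic Casimirs of $so(2)\subset\dots\subset so(n-1)$. Nor does one additional integral force a quadric or a continuous symmetry: Subsection \ref{sex} gives a strictly convex counterexample in $\rr^{16}$. We do not classify billiards with an incomplete family of integrals. In the presence of flat faces we do not claim that a complete family can be chosen commutative.
\end{remark}

\subsection{Sketch of proof of Theorem \ref{tmain} and plan of the paper}

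In Section 2 we show that the integrals of a complete family become algebraically dependent on the geodesics tangent to $S$. This reduces (a) to (b). An integral as in (b) yields an integral $\psi^3\kappa^{2k}$ of the geodesic flow of $S$, where $\kappa$ is the second fundamental form.

In Section 3 we use the invariance of its zero set. If $\rk\kappa\geq2$, then the complex asymptotic lines lie in the complexification of $S$, which is therefore a quadric. If $\rk\kappa=1$, then $S$ is developable. Looking at its edge of regression, we find that it is a cone or a cylinder over a plane curve. We construct an integral of that curve and apply the following local result. It follows from \cite[Theorem 1.25 and Corollary 2.11]{gl}, whose proofs use only reflections in the given arc.

\begin{theorem}[Bialy--Mironov, Glutsyuk]\label{tplane}
Let $n=2$. If an analytic arc with non-zero geodesic curvature has a homogeneous integral of even degree that is non-constant on $\{|v|=1\}$, then it lies in a conic.
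\end{theorem}

To compare different faces, we prove in Section 4 that the integrals of a quadric are exactly the polynomials commuting with its classical quadratic integrals. The proof rests on the monodromy of an Abelian integral. Functions commuting with a complete family commute with one another. In Section 5 this gives conditions (i)--(iii), and an induction proves their sufficiency.

\subsection{Historical remarks}

Integrability of billiards bounded by confocal quadrics goes back to Jacobi and Chasles. For spaces of constant curvature of any dimension see Veselov \cite{ves} and Bolotin \cite{bol2}. The induction in Subsection \ref{ssuf} is a coordinate-free version of the construction of separable coordinates by Kalnins and Miller \cite{km}. The main novelty of Theorem \ref{tmain} is the necessity.

In dimension two, Glutsyuk extended the results of \cite{gl} to rational integrals of projective billiards \cite{gl2,gl3}. A proof of the near-boundary Birkhoff Conjecture for smooth planar tables of positive curvature is presented in the recent preprint \cite{oa}.

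For $n\geq3$, Berger \cite{ber} and Gruber \cite{gru} characterized quadrics by the existence of a caustic, and Glutsyuk \cite{gl4} extended Berger's theorem to spaces of constant curvature. A first integral does not by itself provide a caustic, because a hypersurface in the space of lines need not consist of the tangents to a hypersurface in $\Sigma$. Dragovi\'c and Mironov \cite{dm} found surfaces in $\rr^3$ with integrals of degrees one and two. Smirnov \cite{smi} described the polynomial integrals of bounded Euclidean polytopes. Mironov and Yin \cite{my1,my2} proved that billiards in cones over smooth strictly convex hypersurfaces are integrable, so the word ``polynomially'' cannot be dropped from Theorem \ref{tmain}.

Lemma \ref{ljo} expresses the adiabatic invariant of glancing rays \cite{laz,mel}. Its two-dimensional counterpart is the Hessian formula of \cite{bm1,bm2}, which follows an idea of Tabachnikov \cite{tab}. Subsection \ref{srk2} proves a form of the classical Maschke--Pick--Berwald characterization of quadrics.

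\section{Preliminaries: from complete families to one integral}

\subsection{The moment}\label{smom}

Orthogonality in $E$ always refers to $q$. Since $q$ is positive definite on $E_x$, it vanishes identically on no two-dimensional subspace. For a subspace $U\subset E$ set $U_x=U\cap E_x$. The reflection in the hyperplane $\{a=0\}$, where $q(a)=1$, is
$$\sigma_ax=x-2a(x)qa.$$

The {\it moment} of $(x,v)\in T\Sigma$ is the bivector $M=x\wedge v$. For $e,f\in E$ the Hamiltonian $M(e,f)=e(x)f(v)-f(x)e(v)$ generates the Killing field $x\mapsto e(x)qf-f(x)qe$, which we denote by $e\wedge f$. Its transpose acts on $E$ by
\begin{equation}\label{kill}
\xi\mapsto q(f,\xi)e-q(e,\xi)f.
\end{equation}
Polynomial integrals of the geodesic flow on a connected open subset of $\Sigma$ are exactly the polynomials in $M$ \cite{tak,tho}. Homogeneous components of an integral of a hypersurface are again integrals. The integrals of an open piece of a hyperplane $\{a=0\}$ are the $\sigma_a$-invariant polynomials in $M$.

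The moments of unit vectors form the symplectic manifold $\mcl$ of oriented geodesics.

\subsection{An integral of Joachimsthal type}

Let $S$ be a connected analytic hypersurface with unit normal $\nu$ and second fundamental form $\kappa\not\equiv0$, regarded as a function on $TS\simeq T^*S$. Along a geodesic of $S$ with time $\tau$ one has
\begin{equation}\label{geod}
\frac{dM}{d\tau}=\kappa\,x\wedge\nu.
\end{equation}
We use Fermi coordinates: $(x,p)\in T^*S$, the signed distance $y$ to $S$, and its conjugate momentum $t$. Give $t$ weight 1 and $y$ weight 2.

\begin{lemma}\label{ljo}
Let $\Psi\neq0$ be an integral of $S$. Then $\Psi|_{TS}$ is an integral of the geodesic flow of $S$. If $\Psi|_{TS}=0$, then
\begin{equation}\label{lead}
\Psi=\psi\,(t^2+2\kappa y)^k+\text{terms of weight greater than }2k,
\end{equation}
where $k\geq1$, and $\psi(x,p)\not\equiv0$ is analytic in $x$ and polynomial in $p$. Moreover, $I=\psi^3\kappa^{2k}$ is an integral of the geodesic flow of $S$.
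\end{lemma}

\begin{proof}
The geodesic Hamiltonian is $\frac12(t^2+|p|^2)+y\kappa+O(y^2)$. Its vector field equals $X_{-1}+X_0$ plus terms raising the weight, where $X_{-1}=t\partial_y-\kappa\partial_t$ and $X_0$ is the geodesic field of $S$. The function $\Psi|_{y=0}$ is even in $t$. Hence $X_0\Psi=0$ at $y=t=0$, which is the first statement.

Let $\Psi_j$ be the component of $\Psi$ of weight $j$. The lowest non-zero component is killed by $X_{-1}$, so it equals $\psi u^k$ with $u=t^2+2\kappa y$. Here $k\geq1$ because $\Psi|_{TS}=0$. The next equation is
$$X_{-1}\Psi_{2k+1}+(X_0\psi)u^k+k\psi\frac{X_0\kappa}{\kappa}(u-t^2)u^{k-1}=0.$$
By evenness, $\Psi_{2k+1}$ vanishes at $y=0$. Fix $(x,p)$ with $\kappa\neq0$ and integrate over the arc $u=1$, $-1\leq t\leq1$. On this arc $X_{-1}=-\kappa\,d/dt$, and $y=0$ at both ends. We get $2X_0\psi+\frac{4k}3\psi X_0\kappa/\kappa=0$, that is, $X_0I=0$.
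\end{proof}

\subsection{Analyticity and algebraicity of the boundary}

Recall that {\it Nash} means analytic and semialgebraic.

\begin{lemma}\label{lnash}
Under the assumptions of Theorem \ref{tloc}, every non-empty open subset of $S$ contains an open piece that is an integral hypersurface of a locally defined Nash field of hyperplanes. In particular, this piece is analytic.
\end{lemma}

\begin{proof}
We first find a semialgebraic set $\mathcal W$ of contact elements that contains all $(x,T_xS)$ and has finite fibers outside a proper algebraic subset $Z\subset\Sigma$. In case (b) take the tangent hyperplanes on which the integral vanishes.

In case (a) let $F$ be a maximal independent tuple of integrals and $\mcd=\ker dF$. We claim that generically $\mcd$ contains no non-zero vertical vector. Otherwise its vertical vectors form a subbundle of positive rank over an open set. Along a geodesic arc in this set, the invariant distribution $\mcd$ defines an isotropic space of Jacobi fields. This space contains a smooth family $J_\tau\neq0$ with $J_\tau(\tau)=0$. Then $(\partial_\tau J_\tau)(\tau)=-J_\tau'(\tau)$, so the symplectic product of $J_\tau$ and $\partial_\tau J_\tau$ is $\pm|J_\tau'(\tau)|^2\neq0$. This contradiction proves the claim.

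Thus for $x$ outside some $Z$ the map $F(x,\cdot)$ is an immersion somewhere. The compact group of orthogonal maps of $T_x\Sigma$ preserving it is therefore finite. Let $\mathcal W$ consist of the mirrors of all reflections preserving $F(x,\cdot)$.

After enlarging $Z$, the set $\mathcal W$ is locally over $\Sigma\setminus Z$ a finite disjoint union of graphs of Nash fields. Near a point of $S\setminus Z$ the continuous field $T_xS$ follows one of them. An open subset of $S$ contained in $Z$ contains a piece of a Nash hypersurface, which is locally a regular level set of a Nash function.
\end{proof}

\begin{proposition}\label{palg}
A piece as in Lemma \ref{lnash} with $\kappa\not\equiv0$ contains an open piece that lies in an algebraic hypersurface and satisfies (b) with a homogeneous integral.
\end{proposition}

\begin{proof}
Denote the piece by $S$. Choose a unit vector $v_*\in T_{x_*}S$ with $\kappa(v_*)\neq0$. The geodesics tangent to $S$ near $(x_*,v_*)$ form a hypersurface $Y\subset\mcl$. As is classical, its characteristics are the families of tangents to the geodesics of $S$. Since $\kappa(v_*)\neq0$, each nearby $\ell\in\mcl$ is tangent to the hyperplane field at a unique point $x(\ell)$ close to $x_*$. The map $\ell\mapsto x(\ell)$ is Nash and restricts to a submersion $Y\to S$.

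In case (a) choose homogeneous integrals $G=(G_1,\dots,G_m)$ of even degrees that, together with the energy, form a maximal independent tuple. Regard $G$ as a map on $\mcl$. At a point of $Y$ where $\rk dG=m$, the space $\ker dG$ is isotropic. By Lemma \ref{ljo} it contains the characteristic direction, whose skew-orthogonal complement is $TY$. Hence
\begin{equation}\label{tang}
\ker dG\subset TY\quad\text{at the points of $Y$ where }\rk dG=m.
\end{equation}

To prove algebraicity it suffices to find a semialgebraic set $Y'\subset Y$ such that $x(Y')$ has non-empty interior in $S$. If $Y$ lies in a proper algebraic subset of $\mcl$, then a suitable open piece of $Y$ will do. This covers case (b). Otherwise we can move $(x_*,v_*)$ so that $\rk dG=m$ there. By (\ref{tang}), $Y$ is then locally a union of fibers of $G$. Let $Y'$ be the union of the local fibers through the geodesics in $Y$ tangent to $S$ at $x_*$. This set is semialgebraic and is a union of arcs of characteristics. So $x(Y')$ contains the short geodesics of $S$ leaving $x_*$ in an open set of directions, as required.

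We may now assume that $S$ and $Y$ are semialgebraic. In case (a), (\ref{tang}) shows that $G|_Y$ has rank less than $m$ everywhere. Thus $\phi(G)|_Y=0$ for some polynomial $\phi\neq0$, while $\phi(G)\not\equiv0$ on $\mcl$. Multiplying the homogeneous components of $\phi(G)$ by powers of the energy gives the desired integral. In case (b) take a non-zero homogeneous component of the given integral.
\end{proof}

\section{Asymptotic lines and developable hypersurfaces. Proof of Theorem \ref{tloc}}

A connected analytic piece with $\kappa\equiv0$ lies in a hyperplane. By Proposition \ref{palg}, it remains to treat a small connected algebraic piece $S$ on which $\kappa$ has constant positive rank, and which has a homogeneous integral $\Psi\neq0$ vanishing on $TS$. We show that $S$ lies in a quadric. Let $I$ and $k$ be as in Lemma \ref{ljo}.

\subsection{Case of rank at least two}\label{srk2}

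Let $\widehat S\subset\mathbb{CP}^n$ be the irreducible hypersurface containing $S$. The function $I\not\equiv0$ extends to a holomorphic integral of the geodesic flow of a small complexification of $S$. The flow preserves each irreducible component of $\{I=0\}$, and hence the hypersurface $\{\kappa=0\}$. By (\ref{geod}), a geodesic with $\kappa\equiv0$ is a projective line. Thus every complex tangent line with $\kappa=0$ lies in $\widehat S$.

Cut $\widehat S$ by a generic three-dimensional projective subspace passing near a point of $S$. By Bertini's theorem the section is a reduced irreducible surface of the same degree. On an open piece of it $\kappa$ has rank two, so this piece carries two transversal foliations by lines. Three nearby lines of the first foliation lie in a quadric, since they impose at most nine linear conditions. Each nearby line of the second foliation meets them in three distinct points, so it lies in that quadric too. Therefore $\deg\widehat S=2$.

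\subsection{Case of rank one: the edge of regression}

Now the unit conormal map $S\to E$ has rank one. Locally it equals $\gamma(s(x))$, where $s$ is a submersion onto an interval and $\gamma$ is a regular analytic curve with $q(\gamma)=1$. Thus $\nu=q\gamma$. Differentiating $\gamma(x)=0$ and $\gamma(v)=0$ along the geodesics of $S$, we get
\begin{equation}\label{devel}
\gamma'(x)=0,\qquad \frac{ds}{d\tau}=-\frac{\gamma'(v)}{\gamma''(x)},\qquad \kappa=\frac{\gamma'(v)^2}{\gamma''(x)}.
\end{equation}
Here $\gamma''(x)\neq0$, because $\gamma'$ does not vanish on $T_xS$. In particular, $\gamma,\gamma',\gamma''$ are linearly independent.

\begin{lemma}
The curve $\gamma$ lies in a three-dimensional subspace $U\subset E$.
\end{lemma}

\begin{proof}
Consider the connected analytic manifold
$$\mcn=\{(s,x,v):\ x,v\in V,\ \gamma(x)=\gamma'(x)=\gamma(v)=0,\ \gamma'(v)>0\}.$$
Let $g(s,x,v)$ be the coefficient of $y^k$ in $\Psi((x+y\,q\gamma)\wedge v)$. It is analytic on $\mcn$. For $(x,v)\in TS$ the bivector $(x+y\,q\gamma)\wedge v$ is the moment of a phase point whose Fermi coordinates are $x$, $p+O(y)$, $y+O(y^2)$ and $t=O(y)$. This remains true if a multiple of $x$ is added to $v$. By (\ref{lead}), $g=\psi(2\kappa)^k$ in both cases. Hence the analytic function
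$$\widetilde I=g^3\,\frac{\gamma''(x)^k}{\gamma'(v)^{2k}}$$
on $\mcn$ extends $8^kI$ and is invariant under $v\mapsto v+cx$. It is also invariant under $(x,v)\mapsto(cx,v/c)$, which multiplies $g$ by $c^{-k}$. So it depends only on $s$ and $M=x\wedge v$.

The equations
$$\frac{dx}{ds}=-\frac{\gamma''(x)}{\gamma'(v)}\,v,\qquad\frac{dv}{ds}=-\gamma'(v)\,q\gamma$$
define an analytic vector field on $\mcn$. They give $dM/ds=-\gamma'(v)\,x\wedge\nu$, which is the geodesic flow of $S$ by (\ref{geod}) and (\ref{devel}). Thus $\widetilde I$ is an integral of this field on an open set, and therefore on all of $\mcn$.

Suppose that $\gamma,\gamma',\gamma'',\gamma'''$ are independent for some $s$. Take a point of $\mcn$ with $\gamma''(x)=0$ and $\gamma'''(x)\neq0$. There the derivative of $\gamma''(x)$ along the field is $\gamma'''(x)$. So the field is transversal to the hypersurface $\{\gamma''(x)=0\}$, on which $\widetilde I$ vanishes. Then $\widetilde I\equiv0$, a contradiction. Hence the span of $\gamma,\gamma',\gamma''$ is constant.
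\end{proof}

\subsection{Case of rank one: reduction to dimension two}

The form $q$ is positive definite on the span of $\gamma,\gamma'$. So $(U,q|_U)$ defines a surface $\Sigma^2\subset U^*$ of constant curvature, and the equations $\gamma=\gamma'=0$ define an analytic arc $c(s)$ in it. This arc has tangent lines $\{\gamma(s)=0\}$ and non-zero geodesic curvature. For $x\in S$ the restriction $x|_U$ is proportional to $c(s(x))$. It therefore suffices to prove that $c$ lies in a conic.

Let $\mathcal G$ be the variety of complex two-planes in $V_\cc$ that project injectively to $U_\cc^*$. Each of them is annihilated by one line in $U_\cc$. This defines a bundle $\pi:\mathcal G\to\mathbb P(U_\cc)$ whose fibers are affine spaces. In terms of moments, $\pi$ is the restriction $M\mapsto M|_U\in\Lambda^2U_\cc^*\simeq U_\cc$.

Let $F$ be a real homogeneous polynomial on $\Lambda^2U^*$ whose order of vanishing along each irreducible curve in $\mathbb P(U_\cc)$ equals that of $\Psi$ along its $\pi$-preimage. It vanishes at $[\gamma(s)]$, since tangents to $S$ are Zariski dense in the fiber over this point. In local trivializations, $\Psi/F$ is a polynomial on the fibers whose coefficients have no common factor. So it vanishes identically on only finitely many fibers.

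For generic $s$ the line $L_s=\{M(\gamma,\gamma')=0\}$, which is tangent to the curve $[\gamma]$, avoids the corresponding points and is not contained in $\{F=0\}$. Then the order of $F|_{L_s}$ at any point equals the order of $\Psi|_{\pi^{-1}(L_s)}$ along the fiber over that point.

The geodesics through the points of $S$ with a given value of $s$ are Zariski dense in $\pi^{-1}(L_s)$. Hence $\sigma_{\gamma(s)}$ preserves $\Psi|_{\pi^{-1}(L_s)}$. It permutes the fibers, so it preserves the zero divisor of $F|_{L_s}$. Being an involution, it preserves $F^2$ on the plane $\{M(\gamma,\gamma')=0\}$. This plane consists of the moments of the vectors in $T_{c(s)}\Sigma^2$. Thus $F^2$ is a non-zero integral of $c$ vanishing on its tangent vectors. By Theorem \ref{tplane}, $c$ lies in a conic. Theorem \ref{tloc} is proved. \qed

\section{Polynomial integrals of a quadric}

\subsection{Chasles integrals}

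For a symmetric form $b$ on $V$ set
$$T_b(x\wedge v)=b(x,x)b(v,v)-b(x,v)^2=-\tfrac12\tr(MbMb),$$
where $M$ is regarded as the map $\xi\mapsto\xi(v)x-\xi(x)v$. The equation $T_b=0$ expresses tangency to the quadric $\{b=0\}$. At a point with moment $M$, the Hamiltonian field of $T_b$ coincides with the lift of the Killing field $-2qbMb$.

Let $U\subset E$ be a subspace of dimension $d+1\geq2$, and let $\beta$ be any symmetric form on $U$. Writing $q$ also for $q|_U$, set $W_\la=\ker(\beta-\la q)\subset U$. If $W_\la=0$, then $b_\la=(\beta-\la q)^{-1}$ is a form on $V$ with support $U$. The functions
$$C_\la=\det(\beta-\la q)\,T_{b_\la}$$
will be called {\it Chasles integrals}. By Jacobi's formula for the minors of an inverse matrix, they are polynomial in $\beta$ and $\la$. So they are defined for all $\beta$ and $\la$. We call $x\in\Sigma$ {\it generic} for $\beta$ if it annihilates neither $U$ nor any non-zero $W_\la$.

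\begin{lemma}\label{lch}
1) The functions $C_\la$ commute with one another.

2) Let $x|_U\neq0$. Let $u_1,\dots,u_d$ be an orthonormal eigenbasis of $\beta|_{U_x}$, with eigenvalues $\la_i$. Then
\begin{equation}\label{diag}
C_\la(x\wedge v)=c(x)\sum_iu_i(v)^2\prod_{j\neq i}(\la_j-\la),\qquad c(x)\neq0.
\end{equation}
In particular, on $T_x\Sigma\simeq E_x$ the $C_\la$ have the same linear span as the squared norms of the projections to the eigenspaces.

3) Either $\det(\beta-\la q)$ has degree at least $d-1$ in $\la$, or all the $W_\la$ have a common non-zero vector. Hence non-generic points lie in finitely many proper subspaces of $V$.

4) Let $x|_U\neq0$. If $W_\la=0$, then the $\la$-eigenspace of $\beta|_{U_x}$ is spanned by $b_\la x$ when $b_\la(x,x)=0$, and is zero otherwise. If $W_\la\neq0$ and $x$ is generic, then this eigenspace is $(W_\la)_x$.
\end{lemma}

\begin{proof}
1) The derivative of $T_{b'}$ along the Hamiltonian field of $T_b$ is $4\tr(MbMb'M\,b'qb)$. For $b=b_\la$ and $b'=b_\mu$ one has $(\la-\mu)b'qb=b-b'$. The resulting traces $\tr(MbMbM\,b')$ and $\tr(Mb'Mb'M\,b)$ vanish, because each pairs a skew-symmetric matrix with a symmetric one. Degenerate forms follow by continuity.

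2) Complete the basis by a vector $u_0$ orthogonal to $U_x$ with $u_0(x)=1$. If $b^{ij}$ is the matrix of $b_\la$, then
$$T_{b_\la}=\sum_{i,j\geq1}(b^{00}b^{ij}-b^{0i}b^{0j})u_i(v)u_j(v).$$
Jacobi's formula now gives (\ref{diag}).

3) In this basis the determinant equals
$$(\beta_{00}-\la q_{00})\prod_j(\la_j-\la)-\sum_i\beta_{0i}^2\prod_{j\neq i}(\la_j-\la).$$
Its degree is at least $d-1$ unless $q_{00}$, $\beta_{00}$ and all $\beta_{0i}$ vanish. In that case $u_0\in W_\la$ for all $\la$.

4) A vector $u\in U_x$ lies in the eigenspace if and only if $(\beta-\la q)u$ is a multiple of $x|_U$. This gives the first assertion. If $w\in W_\la$ and $w(x)\neq0$, then pairing with $w$ shows that the multiple is zero.
\end{proof}

From now on in this section, $Q=\{b=0\}$ is a curved quadric with support $U$ and dual form $\beta$. The cone over any open piece of its regular part is Zariski dense in the irreducible cone $\{b=0\}$. So the conormals $bx$ along this piece span $U$. They satisfy $\beta(bx)=0<q(bx)$, hence every $W_\la$ is a proper subspace of $U$.

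\begin{lemma}\label{lsub}
The operator $bq$ is scalar on a subspace $U'\subset E$ if and only if
\begin{equation}\label{subo}
U'\perp U\quad\text{or}\quad U'\subset W_\la\ \text{for some }\la.
\end{equation}
A curved quadric with support $U'$ is subordinate to $Q$ if and only if (\ref{subo}) holds. If a Killing field $e\wedge f\neq0$ preserves $b$, then the span of $e,f$ satisfies (\ref{subo}).
\end{lemma}

\begin{proof}
The kernel of $bq$ is $U^\perp$, and its eigenspace with eigenvalue $\mu\neq0$ is $W_{1/\mu}$. Also $W_0=0$. This proves the first statement. Next,
$$b(\sigma_ax,\sigma_ax)-b(x,x)=-4a(x)\bigl(bqa-b(qa,qa)a\bigr)(x).$$
The right-hand side has rank at most two. So $\sigma_a$ preserves $Q$ if and only if it preserves $b$, that is, $a$ is an eigenvector of $bq$. Since there are finitely many eigenvalues and the conormals span the support, the second statement follows. Finally, the derivative of $b(x,x)$ along $e\wedge f$ is $2(e\cdot bqf-f\cdot bqe)(x)$. If it vanishes, then $bqe=\mu e$ and $bqf=\mu f$ for some $\mu$, by unique factorization.
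\end{proof}

The rest of the section proves the following theorem.

\begin{theorem}\label{tcent}
A polynomial $\Psi(M)$ is an integral of an open piece of the regular part of $Q$ if and only if it commutes with all the Chasles integrals of $Q$.
\end{theorem}

\subsection{Reflection as a flow}

We may assume $\Psi$ homogeneous. Set $R(\la)=T_{b_\la}$, and let $X_\la$ be its Hamiltonian field on $\mcl$. Choose a point $x_*$ of the piece and a unit vector $v_*\in T_{x_*}Q$ with $b(v_*,v_*)\neq0$. This is possible because $\rk b\geq3$. Changing the sign of $b$ if necessary, assume $b(v_*,v_*)>0$.

Since $db_\la/d\la=b_\la qb_\la$, the quadrics $Q_\la=\{b_\la=0\}$ foliate a neighborhood of $x_*$. At the geodesic $\ell_*=x_*\wedge v_*$ one has $R(0)=0$ and $R'(0)=q(bx_*)b(v_*,v_*)>0$. So for $\ell$ near $\ell_*$ the function $R$ has a simple root $\alpha=\alpha(\ell)$ near zero. It is the non-degenerate local maximum of $\la$ along $\ell$. The equation $\alpha=0$ is a regular equation of the hypersurface of geodesics tangent to $Q$.

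For $\alpha>0$ and $0\leq\la\leq\alpha$, let $f_\la(\ell)$ be the reflection of $\ell$ in $Q_\la$ at the second intersection point near $x_*$. Then $f_\alpha(\ell)=\ell$.

\medskip
{\bf Claim.} {\it For $\la<\alpha$ one has $\partial_\la f_\la(\ell)=-X_\la(f_\la(\ell))/(2\sqrt{-R(\la)})$.}

\begin{proof}
In this computation write $b$ for $b_\la$ and denote $\partial_\la$ by a dot. Let $x$ be the reflection point and $v$ the incoming unit velocity. Set
$$\xi=bx,\quad\nu=q\xi,\quad\rho=q(\xi),\quad a=\xi(v)=\sqrt{-R(\la)},\quad w=v-\frac{2a}\rho\nu.$$
The vector $\dot v$ is proportional to $x$. Differentiating $b(x,x)=0$, we find successively
$$\dot x=-\frac\rho{2a}v,\qquad\dot\xi=-\frac\rho{2a}bw,\qquad\partial_\la\frac a\rho=\frac{\dot\xi(w)}\rho=-\frac{b(w,w)}{2a}.$$
Hence the outgoing moment $M'=x\wedge w=M-2(a/\rho)\,x\wedge\nu$ satisfies
$$\dot M'=\frac{b(w,w)}a\,x\wedge\nu+w\wedge\nu+x\wedge qbw.$$
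The Killing field $Z=-2qbM'b$ gives $Zx=2a\nu$ and $Zw=-2b(w,w)\nu-2a\,qbw$. Thus $X_\la=Zx\wedge w+x\wedge Zw=-2a\dot M'$.
\end{proof}

The fields $X_\la$ commute, span a finite-dimensional space and preserve all the functions $R(\mu)$. Write $-R(\la)=(\alpha-\la)m(\la)$. By the Claim, $f_0$ is the time-one map of the field
$$\int_0^\alpha\frac{X_\la\,d\la}{2\sqrt{-R(\la)}}=\sqrt\alpha\,\eta,\qquad\eta=\int_0^1\frac{X_{\alpha s}\,ds}{2\sqrt{(1-s)m(\alpha s)}}.$$
The field $\eta$ is analytic near $\ell_*$ and preserves $\alpha$.

If $\Psi$ commutes with all the $R(\la)$, then $\Psi\circ f_0=\Psi$. By Zariski density, $\Psi$ is then preserved by reflection at all regular points of $Q$. This proves the ``if'' part of Theorem \ref{tcent}.

Conversely, let $\Psi\circ f_0=\Psi$. Suppose that $\eta\Psi=\alpha^jg$ with $g$ not identically zero on $\{\alpha=0\}$. Then $\Psi\circ f_0-\Psi=\alpha^{j+1/2}(g+O(\sqrt\alpha))$, which is impossible. Hence $\eta\Psi=0$, that is,
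\begin{equation}\label{abel}
\int_0^\alpha\frac{X_\la\Psi}{\sqrt{-R(\la)}}\,d\la=0.
\end{equation}

\subsection{A lemma on Abelian integrals}

Let $\mathcal P_h$ be the space of complex polynomials in $\la$ of degree at most $h$.

\begin{lemma}\label{label}
Let $h\geq1$, and let $D$ be a polynomial with $D(0)\neq0$ and $1\leq\deg D\leq h+2$. Let $P\mapsto N_P$ be a polynomial map $\mathcal P_h\to\mathcal P_h$. Suppose that
$$\int_0^\alpha\frac{N_P\,d\la}{\sqrt{PD}}=0$$
for all $P$ in a neighborhood of the set $\{P(0)=0\neq P'(0)\}$, where $\alpha$ is the root of $P$ close to zero. Then $N_P\equiv0$.
\end{lemma}

\begin{proof}
Let $P=(\la-\alpha)P_1$, where $P_1$ is a fixed generic polynomial of degree $h-1$. Let $\Delta$ be the zero set of $P_1D$. In any simply connected domain in $\cc\setminus\Delta$ containing 0, the square of the integral is a holomorphic function of $\alpha$, so it vanishes. Thus for a fixed $\alpha\notin\Delta\cup\{0\}$ the integral vanishes along {\it every} simple arc from 0 to $\alpha$ in $\cc\setminus\Delta$.

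Consider the solution $r=(PD)^{-1/2}\int_0^\la N_P(PD)^{-1/2}d\la$ of the equation
\begin{equation}\label{ode}
PD\,r'+\tfrac12(PD)'r=N_P,\qquad r(0)=0.
\end{equation}
Along each of these arcs it continues to the same germ $(PD)^{-1/2}\int_\alpha^\la N_P(PD)^{-1/2}d\la$, which is holomorphic at $\alpha$. Choose $|\Delta|+1$ such arcs, disjoint except for their ends, that cut the Riemann sphere into disks each containing one point of $\Delta\cup\{\infty\}$. The function $r$ is single-valued near their union. Since (\ref{ode}) is non-singular in the punctured disks, $r$ extends to a single-valued function on $\cc\setminus\Delta$. It has at most power growth at the punctures, so it is rational.

Suppose that $r\neq0$. At a root of $PD$ of multiplicity $e$, a pole of $r$ of order $j\geq e$ would produce a pole on the left of (\ref{ode}), since $\frac e2-j\neq0$. The roots of $P$ are simple and are not roots of $D$. So $r$ has at most $\deg D-1$ finite poles, counted with multiplicity. As $r(0)=0$, we get $r\sim c\la^\delta$ at infinity, with $c\neq0$ and $\delta\geq2-\deg D$. Then
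$$\delta+\tfrac12(h+\deg D)\geq2+\tfrac12(h-\deg D)>0.$$
So the leading terms on the left of (\ref{ode}) do not cancel, and $\deg N_P=h+\deg D+\delta-1>h$. This is a contradiction. Hence $r=0$, and $N_P=0$ for generic $P$.
\end{proof}

\subsection{End of proof of Theorem \ref{tcent}}

Let $B(\la)=\prod(\mu-\la)^{\dim W_\mu-2}$, the product being taken over all $\mu$ with $\dim W_\mu\geq2$. Set
$$h=d-1-\deg B,\qquad P=C_\la/B,\qquad D=\det(\beta-\la q)/B,\qquad N=D\cdot X_\la\Psi.$$
By Lemma \ref{lch}, at a generic $x$ the form $\beta|_{U_x}$ has exactly $h+1$ distinct eigenvalues, and $P\in\mathcal P_h$. Moreover, $D$ is a polynomial with $D(0)\neq0$ and $h\leq\deg D\leq h+2$. We have $R=P/D$, and $h\geq1$ since $R$ has a simple root. The coefficients of $N$ are the Poisson brackets of $\Psi$ with those of $P$. So $N\in\mathcal P_h$, and it depends polynomially on $M$.

Equation (\ref{abel}) reads $\int_0^\alpha N(PD)^{-1/2}d\la=0$. The square of this integral is holomorphic in a neighborhood of the set
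$$\{(x,v)\in V_\cc\times V_\cc:\ P(0)=0\neq P'(0)\}.$$
This set is connected, because the Gram determinant $T_b(x\wedge v)$ of a form of rank at least three is an irreducible polynomial. By homogeneity, the integral vanishes on an open set of real points near $(x_*,v_*)$. Hence it vanishes near the whole set.

Suppose that $N\neq0$ at some $(x,v)\in T\Sigma$. We may take $x$ generic and $v=v'+v_0+\dots+v_h$, where $v'\perp U_x$ and the $v_i$ are non-zero eigenvectors with distinct eigenvalues $\mu_i$. On the affine space $\{v'+\sum z_iv_i:z\in\cc^{h+1}\}$ formula (\ref{diag}) gives
$$P=c(x)\sum_iz_i^2|v_i|^2\prod_{j\neq i}(\mu_j-\la).$$
So the $z_i^2$ are linear coordinates on $\mathcal P_h$. On this affine space write
$$N=\sum_{\epsilon\in\{0,1\}^{h+1}}z^\epsilon N^\epsilon_P,$$
with $N_P^\epsilon$ polynomial in $P$. Changing the signs of the $z_i$ shows that each $N^\epsilon_P$ satisfies the hypothesis of Lemma \ref{label}. So they all vanish, a contradiction. Thus $X_\la\Psi\equiv0$, and Theorem \ref{tcent} is proved. \qed

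\section{Proof of main theorems}

Let $\mca$ be the algebra of polynomial integrals of the billiard. Let $\overline\Gamma\subset GL(V)$ be the real Zariski closure of the group $\Gamma$ from Definition \ref{dconf}. Its identity component $\Gamma^0$ has finite index, and its Lie algebra $\fa$ consists of Killing fields.

\subsection{Necessity of confocality in Theorem \ref{tmain}}

Let $\mca$ be complete. By Theorem \ref{tloc} the pieces of faces are dense in the boundary. The Hamiltonian field of a function commuting with $\mca$ lies in the common kernel of the differentials of $\mca$, which is generically isotropic. Therefore {\it any two functions commuting with $\mca$ commute with each other.}

The group $\overline\Gamma$ fixes each element of $\mca$. So the Hamiltonians of $\fa$ commute with $\mca$, and $\fa$ is abelian. This proves (iii).

Let $Q=\{b=0\}$ and $Q'=\{b'=0\}$ be distinct quadrics, each of which is a curved face or its image under an element of $\Gamma$. Every element of $\mca$ is an integral of both. By Theorem \ref{tcent} their Chasles integrals commute with $\mca$, and hence with each other. By the same theorem, $T_b$ is an integral of $Q'$.

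We use the notation $U,\beta,W_\la$ for $Q$. Let $x$ be a regular point of $Q'\setminus Q$ that is generic for $\beta$. The eigenvalues $\la_i$ are non-zero by Lemma \ref{lch}, and $T_b(x\wedge v)$ is a non-zero multiple of $\sum u_i(v)^2/\la_i$. This quadratic form is preserved by the reflection in $T_xQ'$, so $b'x$ is one of its eigenvectors. By Lemma \ref{lch}, one of the following three cases holds on an open piece of $Q'$.

\smallskip
Case 1): $b'x$ is proportional to $b_\la x$, where $W_\la=0$ and $b_\la(x,x)=0$. Here $\la=\beta(b'x)/q(b'x)$ is a smooth function of $x$. Differentiating $b_\la(x,x)=0$ along $Q'$ gives $q(b_\la x)\,d\la=0$. So $\la$ is constant, and $Q'$ is confocal with $Q$.

Case 2): $b'x\in W_\la$ for a fixed $\la$. Then the support of $Q'$ lies in $W_\la$. By Lemma \ref{lsub}, $Q'$ is subordinate to $Q$.

Case 3): $b'x\perp U_x$. Then the restriction of $qb'x$ to $U$ is proportional to that of $x$. So the quadratic map $x\mapsto bx\wedge bqb'x$ vanishes on $Q'$, and it equals $b'(x,x)\omega$ for a constant $\omega\in\Lambda^2E$. If $\omega\neq0$, then all the vectors $bx$ lie in the two-plane of $\omega$, contrary to $\rk b\geq3$. Thus $bx\wedge bqb'x\equiv0$, whence $bqb'=\mu b$ for a constant $\mu$. Transposing, we see that $b'q=\mu$ on $U$. By Lemma \ref{lsub}, $Q$ is subordinate to $Q'$.
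\smallskip

This proves (i). Now let $Q'=\sigma(Q)$, where $\sigma$ is the reflection in a flat face. The supports $U$ and $\sigma(U)$ have the same dimension, so neither is a proper subspace of the other. Their intersection has dimension at least two, so they are not orthogonal. Thus subordination is impossible, and (ii) follows.

\subsection{Sufficiency of confocality in Theorem \ref{tmain}}\label{ssuf}

Let the billiard be countably confocal. Then $\Gamma^0$ is abelian.

\begin{lemma}\label{lplanes}
The algebra $\fa$ is spanned by Killing fields $e_i\wedge f_i$ whose planes $\Pi_i=\operatorname{span}(e_i,f_i)$ are pairwise orthogonal.
\end{lemma}

\begin{proof}
The group $\Gamma_0=\Gamma\cap\Gamma^0$ is abelian, normal and of finite index in $\Gamma$. The transfer homomorphism $\Gamma\to\Gamma_0$ takes values of order at most two, since $\Gamma$ is generated by involutions. On $\Gamma_0$ it equals $g\mapsto\prod_{c\in\Gamma/\Gamma_0}cgc^{-1}$. Passing to the Zariski closure and differentiating, we get $\sum_c\Ad_c=0$ on $\fa$. So $\fa$ is spanned by the elements $Z-\Ad_cZ$, and hence by those for which $c$ is a generating reflection $\sigma_a$. Each of the latter has the form $a\wedge f$.

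Let $e\wedge f$ and $e'\wedge f'$ commute and have distinct planes $\Pi,\Pi'$. The operator (\ref{kill}) maps $\Pi'$ into $\Pi\cap\Pi'$. If this intersection is zero, then $\Pi\perp\Pi'$. If it is a line, we may assume that it is spanned by $e$. Then $e\perp\Pi'$, and by symmetry $e\perp\Pi$. So distinct non-orthogonal planes have a common radical $\rr e$. Replace all the planes with a given radical $\rr e$ by the planes $\operatorname{span}(e,f_i)$, where the $f_i$ form an orthogonal basis of their sum modulo $e$.
\end{proof}

By (ii), $\Gamma$ preserves the support of each curved face and sends its dual form $\beta$ to $\pm\beta+cq$. So an element of $\Gamma^0$ sends $\beta$ to $\beta+cq$. The set of roots of $\det(\beta-\la q)$ is then invariant under the shift by $c$. This set is finite and non-empty by Lemma \ref{lch}, so $c=0$. Thus $\fa$ preserves the form $b$ of each curved face.

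By a {\it block} we mean either the pencil of a curved face, with its support and its Chasles integrals, or a plane $\Pi_i$, with support $\Pi_i$ and integral $M(e_i,f_i)^2$. By (i) and Lemmas \ref{lsub} and \ref{lplanes}, any two distinct blocks have the following property: either their supports are orthogonal, or one block is a pencil and the support of the other lies in one of its kernels $W_\la$.

\begin{lemma}\label{ltree}
For every subspace $U\subset E$ of dimension $d+1$ there is a linear space $\mck(U)$ of commuting quadratic forms in $M|_U$ with two properties. It contains the integrals of all blocks supported in $U$. For $x$ in a dense open subset of $\Sigma$, its restriction to $T_x\Sigma$ contains $d$ independent functions.
\end{lemma}

\begin{proof}
We use induction on $d$. For $d=0$ take the zero space. For $d=1$ take the span of $M(e,f)^2$, where $e,f$ is a basis of $U$. Let $d\geq2$. We choose a form $\beta$ on $U$, not a multiple of $q$, such that every block supported in $U$ is either the pencil of $\beta$ or is supported in some $W_\la$.

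If some block has support $U$, take its dual form. Otherwise let $U_1$ be a maximal support in $U$. Let $U_2$ be the sum of the supports in $U$ that are not contained in $U_1$. (Both are zero if there are no blocks.) Then $U_1\perp U_2$. If $U_1+U_2\neq U$, let $\beta$ be the square of a non-zero linear function vanishing on $U_1+U_2$. If $U_1+U_2=U$, set $\beta(u_1+u_2)=q(u_2)$ for $u_i\in U_i$. This is well defined because $U_1\cap U_2\subset\ker q|_U$, and it gives $U_1\subset W_0$ and $U_2\subset W_1$.

The $W_\la$ are pairwise orthogonal proper subspaces of $U$. Only finitely many of them have dimension at least two, since the corresponding $\la$ are eigenvalues of $\beta|_{U_x}$. Let $\mck(U)$ be spanned by the Chasles integrals of $\beta$ and the spaces $\mck(W_\la)$ for these $\la$. By (\ref{kill}), a Killing field in $\Lambda^2W_\la$ preserves $U$, $q$ and $\beta-\la q$, and it kills $W_\mu$ for $\mu\neq\la$. Together with Lemma \ref{lch}, this shows that $\mck(U)$ is commutative.

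At a generic $x$, decompose $U_x$ into the eigenspaces of $\beta$. For each one-dimensional eigenspace the Chasles integrals supply the function $u_i(v)^2$. Every other eigenspace equals some $(W_\la)_x$. For it, $\mck(W_\la)$ supplies $\dim(W_\la)_x$ independent functions of the corresponding component of $v$. Altogether we get $d$ independent functions.
\end{proof}

Let $\mca_1$ be the algebra of polynomials in $M$ that commute with the integrals of all blocks. It contains $\mck(E)$, and hence $n$ independent commuting functions. So it is complete. By Theorem \ref{tcent} it consists of integrals of all the curved faces.

The algebra $\mca_1$ can also be described as the centralizer of $\fa$ and of the Chasles integrals of the faces. So $\Gamma$ acts on it, through the finite group $\Gamma/\Gamma_0$. Thus $\mca_1$ is algebraic over $\mca_1^\Gamma$, and $\mca_1^\Gamma$ is complete too. Its elements are integrals of all the faces. By continuity of the tangent hyperplanes, they are integrals of the billiard. If there are no flat faces, then $\mck(E)\subset\mca$. Theorem \ref{tmain} is proved. \qed

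\subsection{Smooth connected boundary. Proof of Theorem \ref{tsmooth}}

Set $S=\partial\Omega$. The billiard is countably confocal by Theorem \ref{tmain}.

Case 1): there is a curved face $Q$. Let $x$ be a regular point of $Q$ in the closure of the interior of $S\cap Q$ in $S$. Near $x$ the quadrics $Q_\la$ form a foliation. By Lemma \ref{lch}, its normal at a point $y$ spans an eigenspace of $\beta|_{U_y}$.

For $y$ in a piece of a face, the reflection in $T_yS$ permutes the eigenspaces of $\beta|_{U_y}$. For a flat face this follows from (ii). For a curved face it holds because the Chasles integrals of $Q$ belong to $\mca_1$. If $y$ is close to $x$, this reflection sends the normal to the foliation nearly to its opposite. Distinct eigenspaces are orthogonal, so it sends the normal exactly to its opposite. Thus $S$ is tangent to the foliation on a dense subset of a neighborhood of $x$, and hence on all of it. So $S$ coincides with $Q$ near $x$.

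Consequently $S$ contains a connected component $Q^\circ$ of the regular part of $Q$. Suppose that its closure contains a singular point $z$. For $y\in Q^\circ$ near $z$ the segment $[y,z)$ lies in $Q^\circ$, and the tangent hyperplane is constant along it. This hyperplane must be tangent to $S$ at $z$, so it does not depend on $y$. That is impossible for a curved quadric. Therefore $Q^\circ$ is closed, and $S=Q^\circ$.

Case 2): all faces are flat. Let $a_y$ be a continuous unit conormal to $S$ near a point $x$. By density, $\sigma_{a_y}\in\overline\Gamma$ for all $y$. For $y$ near $x$ the product $\sigma_{a_x}\sigma_{a_y}$ is close to the identity, and taking its logarithm gives $a_x\wedge a_y\in\fa$. The planes of these elements share the vector $a_x$, and $q(a_x)=1$. By the proof of Lemma \ref{lplanes} they coincide. So all the $a_y$ lie in one plane $\operatorname{span}(a_x,a)$.

Outside $\{a=0\}$, the hypersurface $S$ is then tangent to the level sets of $a_x/a$. So $a_y$ is locally constant there. If $a(x)=0$, then $\{a=0\}$ is transversal to $S$ at $x$ and cuts a neighborhood of $x$ in $S$ into two connected halves. In either case $a_y$ is constant near $x$, by continuity. Hence $S$ is a hyperplane. \qed

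\subsection{One integral without continuous symmetries}\label{sex}

\begin{proposition}
There is a bounded strictly convex billiard in $\rr^{16}$ with analytic boundary that is not an ellipsoid, has a finite isometry group, and has a quadratic integral independent of the energy.
\end{proposition}

\begin{proof}
The octonionic Hopf map $\chi:S^{15}\to S^8=\mathbb O\cup\{\infty\}$ has components $\langle A_ix,x\rangle$, $0\leq i\leq8$, where the $A_i$ are symmetric anticommuting involutions of $\rr^{16}=\mathbb O^2$. Its fibers are the unit spheres of the subspaces $\{(y,my)\}$, $m\in\mathbb O$, and $\{(0,y)\}$.

For $|x|=1$ the operator $A=\sum\langle A_ix,x\rangle A_i$ is a symmetric involution. Its $(+1)$-eigenspace is spanned by the fiber through $x$. The vectors $A_ix$ form an orthonormal basis of the sum of $\rr x$ and its $(-1)$-eigenspace. It follows that, for all $x\neq0$,
$$\sum_i\bigl(\langle A_ix,x\rangle\langle A_iv,v\rangle-\langle A_ix,v\rangle^2\bigr)+2\bigl(|x|^2|v|^2-\langle x,v\rangle^2\bigr)=3|x|^2|v_{\rm fib}|^2,$$
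where $v_{\rm fib}$ is the component of $v$ tangent to the rescaled fiber through $x$. The left-hand side is a polynomial in the moment. The right-hand side is preserved by reflection in any hypersurface made of rescaled fibers.

Take the hypersurface $|x|=1+\varepsilon f(\chi(x/|x|))$ with small $\varepsilon>0$. Here $f$ is an analytic Morse function whose critical points include $0$, $\infty$ and the eight basic units of $\mathbb O$. A connected group of isometries of this hypersurface fixes the origin and preserves each critical fiber. So it consists of maps $(y,z)\mapsto(Ly,Lz)$ with $L$ commuting with all left multiplications. These generate $\operatorname{End}(\rr^8)$, so the group is trivial. Finally, an ellipsoid with a finite isometry group has only isolated critical points of $|x|$, whereas our hypersurface has critical 7-spheres.
\end{proof}

\end{document}
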